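# AF embeddings of higher-rank graph algebras without cofinality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the C\*-algebra of a higher-rank graph embeds into an AF algebra if and only if it is stably finite. For row-finite graphs without sources, this happens exactly when the matrix condition of Clark, an Huef and Sims holds. No cofinality is assumed, the rank is arbitrary, and finitely aligned graphs and twists are allowed. The proof also characterises AF-embeddability of $C(X)\rtimes\mathbb Z^k$ for every action on a Cantor set, which settles the zero-dimensional case of a question of Voiculescu.

## 1. Introduction

### Previous results

Let $\Lambda$ be a row-finite $k$-graph with no sources and coordinate matrices $A_i(v,w)=|v\Lambda^{e_i}w|$. Consider the condition

$$\Big(\sum_{i=1}^k\operatorname{im}(1-A_i^t)\Big)\cap\mathbb N\Lambda^0=\{0\}.\tag{M}$$

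For *cofinal* $\Lambda$, Clark, an Huef and Sims [5, Theorem 1.1] proved that (M) is equivalent to stable finiteness of $C^*(\Lambda)$, to quasidiagonality, and to the existence of a faithful graph trace. For $k=2$ they added AF-embeddability. Schafhauser's embedding theorem [19, Theorem A], applied to a full corner, gives AF-embeddability under (M) for cofinal graphs of every rank.

That argument needs a faithful trace, which need not exist without cofinality. The non-cofinal problem was solved for $k=1$ [18], and for 2-graphs with no cycles in one of the two colours [5, Theorem 5.1]. Stable finiteness has also been characterised for finite locally convex $k$-graphs [14], and sufficient conditions are known for certain extensions of 2-graph algebras [1].

The situation for crossed products is similar. Pimsner [15] characterised AF-embeddability of $C(X)\rtimes\mathbb Z$, and Brown [3] that of $A\rtimes\mathbb Z$ for $A$ an AF algebra. Given an invariant probability measure of full support, $C(X)\rtimes G$ is AF-embeddable for $G=\mathbb Z^k$ by Lin [12], and for countable amenable $G$ by Schafhauser [19]. Voiculescu [24] asked when $C(X)\rtimes\mathbb Z^2$ is AF-embeddable. This is Problem XI of [21], and the November 2026 survey [20] records it as unsolved even when $X$ is the Cantor set.

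### New results

**Theorem A.** *Let $k\ge1$, let $\Lambda$ be a finitely aligned $k$-graph, and let $c$ be a $\mathbb T$-valued 2-cocycle on $\Lambda$. The following are equivalent.*

- (a) *$C^*(\Lambda,c)$ is AF-embeddable.*
- (b) *$C^*(\Lambda,c)$ is quasidiagonal.*
- (c) *$C^*(\Lambda,c)$ is stably finite.*
- (d) *In the untwisted algebra $C^*(\Lambda)$, the additive group generated by the elements $s_\lambda s_\lambda^*-s_\lambda^*s_\lambda$ contains no nonzero positive operator.*

*If $\Lambda$ is row-finite with no sources, these are also equivalent to the following.*

- (e) *Condition* (M) *holds.*
- (f) *There are a totally ordered real vector space $V$ and a map $g:\Lambda^0\to V$ with $g(v)>0$ and $g(v)=\sum_{\lambda\in v\Lambda^n}g(s(\lambda))$ for all $v\in\Lambda^0$ and $n\in\mathbb N^k$.*

In particular, (a)–(c) do not depend on the twist.

One cannot require $V=\mathbb R$ in (f). Consider the 1-graph whose edges have (range, source) equal to $(v_n,v_{n+1})$, $(v_n,w_{n+1})$ and $(w_n,w_{n+1})$ for $n\ge0$. It has no cycles, so its algebra is AF. But every graph trace satisfies $g(v_0)\ge n\,g(w_0)$ for all $n$.

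Call a \*-algebra *ultramatricial* if it is the union of an increasing sequence of finite-dimensional C\*-algebras. For an action $\alpha$ of $G$ on $A$, let $H_\alpha\subseteq K_0(A)$ be the subgroup generated by all elements $x-K_0(\alpha_g)x$.

**Theorem B.** *Let $G$ be a countable amenable group whose finitely generated subgroups have finite asymptotic dimension, for example an abelian or virtually polycyclic group. Let $\alpha$ be an action of $G$ on an AF algebra $A$ which leaves invariant a dense ultramatricial \*-subalgebra $\mathcal A$. Then AF-embeddability, quasidiagonality and stable finiteness of $A\rtimes_\alpha G$ are each equivalent to*

$$H_\alpha\cap K_0(A)^+=\{0\}.\tag{K}$$

Taking $\mathcal A$ to be the locally constant functions gives the following.

**Corollary C.** *Let such a group $G$ act on a totally disconnected compact metrizable space $X$. Then $C(X)\rtimes G$ is AF-embeddable if and only if it is stably finite. This holds if and only if no nonzero nonnegative function is a finite sum $\sum_i(f_i-f_i\circ g_i)$ with $f_i\in C(X,\mathbb Z)$ and $g_i\in G$.*

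For $G=\mathbb Z$, Brown's theorem needs no invariant subalgebra $\mathcal A$. In general this hypothesis cannot be dropped.

**Proposition D.** *There is an action of $\mathbb Z^3$ on an AF algebra which is trivial on $K_0$ and whose crossed product is not stably finite.*

### Method and credit

We replace the missing trace by one with values in a totally ordered vector space. We then construct an equivariant projection-valued map on the contractible free $G$-complex $EG$, one simplex at a time, with Lipschitz constants depending only on the dimension. The obstructions are Chern numbers. They vanish because we make the Chern integral over every simplex of positive even dimension exactly zero. The resulting projections asymptotically reduce a representation of the crossed product, and the compressions converge to an embedding.

Total orderings of $K_0$ were used for AF embeddings by Spielberg [23]. Spreading a homotopy along long towers goes back to Berg and is used in [3, 15]. Lipschitz control of homotopies appears in Nakamura's work on $\mathbb Z^2$-actions [13]. Extracting uniform bounds from the K-theory of a product algebra is a familiar device in classification theory [6]. For almost equivariant maps into simplicial complexes, see [10].

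Throughout, $\mathbb K$ denotes the compact operators. AF-embeddability implies quasidiagonality, which implies stable finiteness [4, §7.1]. A nonzero projection over a stably finite algebra has nonzero $K_0$-class.

## 2. Coefficient algebras

**Lemma 2.1.** *Let $M$ be an abelian group, and let $P\subseteq M\setminus\{0\}$ be closed under addition. Then $V=M\otimes_{\mathbb Z}\mathbb R$ can be made a totally ordered real vector space in which $p\otimes1>0$ for all $p\in P$.*

*Proof.* Suppose $\sum_{i=1}^n r_i(p_i\otimes1)=0$ with $n\ge1$, $p_i\in P$ and $r_i>0$. The real linear relations among the $p_i\otimes1$ are spanned by the rational ones, so we may take the $r_i$ to be positive integers. Then $\sum r_ip_i$ is a torsion element of $P$, which is impossible.

Thus $P\otimes1$ lies in a set that omits $0$ and is closed under addition and multiplication by positive scalars. Let $Q$ be a maximal such set. If $v\neq0$ and $-v\notin Q$, then $Q\cup\mathbb R_{>0}v\cup(Q+\mathbb R_{>0}v)$ is another such set, so $v\in Q$. Hence $Q$ is the strictly positive cone of a total order. ∎

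For this section and the next, fix a totally ordered real vector space $V$ with an order unit $u$. Put $V_{\mathbb C}=V\otimes_{\mathbb R}\mathbb C$ and $|v|=\max(v,-v)$.

A *coefficient algebra* is a unital ultramatricial \*-algebra $\mathcal B$, together with an order isomorphism of $K_0(\mathcal B)$ onto a $\mathbb Q$-subspace $W\subseteq V$ sending $[1]$ to $u$. We use two standard facts.

- Every countable $\mathbb Q$-subspace $W\ni u$ occurs, because countable totally ordered groups are dimension groups [8].
- Every positive unit-preserving homomorphism between the $K_0$-groups of unital ultramatricial algebras is induced by a unital \*-homomorphism [9].

So we can *enlarge* $\mathcal B$: it embeds unitally in a coefficient algebra whose $K_0$-group contains any prescribed countable subset of $V$, compatibly with the inclusions into $V$. The union of a sequence of successive enlargements is again a coefficient algebra.

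Let $M_\infty(\mathcal B)$ denote the finitely supported matrices over $\mathcal B$. There is a unique linear trace

$$\operatorname{Tr}:M_\infty(\mathcal B)\to V_{\mathbb C}$$

sending each projection to its $K_0$-class. On a finite-dimensional subalgebra $\bigoplus_iM_{n_i}$ whose minimal projections have classes $v_i$, it is $\sum_i v_i\operatorname{tr}_i$, with $\operatorname{tr}_i$ the unnormalised matrix trace. These formulas are compatible because they agree on projections.

For a nonzero projection $q\in\mathcal B$, put

$$\mathcal M_q=M_\infty(q\mathcal Bq),\qquad \operatorname{Gr}(q)=\{p\in\mathcal M_q: p=p^*=p^2,\ \operatorname{Tr}p=\operatorname{Tr}q\}.$$

The algebra $\mathcal M_q$ has the following properties.

**(P1)** Projections with equal traces are equivalent. If $e$ is a projection and $w\in W$ satisfies $0\le w\le\operatorname{Tr}e$, then $e$ has a subprojection of trace $w$.

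**(P2)** If $F\subseteq\mathcal M_q$ is a finite-dimensional \*-subalgebra and $\kappa\in K_0(F)$ has trace zero, then $\kappa$ vanishes in $K_0(F')$ for some finite-dimensional $F'\supseteq F$.

**(P3)** For such an $F$ and any $N\ge1$, there is a \*-homomorphism $\theta:F\otimes M_{2N}\to\mathcal M_q$ with $\theta(x\otimes(1_N\oplus0_N))=x$.

Property (P1) follows from cancellation and the identification of the ordered group $K_0(\mathcal B)$. Property (P2) follows from (P1) and continuity of $K_0$. For (P3), use (P1) to split a minimal projection in each summand of $F$ into $N$ equivalent pieces. This extends the inclusion of $F=F\otimes1$ to a homomorphism $F\otimes M_N\to M_n(q\mathcal Bq)$ for some $n$. Now pass to $2\times2$ matrices.

## 3. Uniform fillings

Give the standard simplex $\Delta^m$ and its boundary the $\ell^1$-metric, and fix a vertex $x_0$. Write $\frac12\Delta^m$ for the simplex shrunk by half about its barycentre.

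A projection-valued map is *tame* if it is Lipschitz and takes values in a finite-dimensional \*-subalgebra. For a tame map $f$ on $\Delta^{2j}$, or on the oriented boundary $\partial\Delta^{2j+1}$, define

$$\operatorname{ch}(f)=\frac1{j!}\Big(\frac{i}{2\pi}\Big)^j\int\operatorname{Tr}\big(f\,(df)^{2j}\big)\in V.$$

The derivative exists almost everywhere by Rademacher's theorem. The value lies in $V$ because the Chern form is real in each matrix summand. On $\partial\Delta^1$, the integral is the difference of the traces at the two endpoints. For maps into $M_n(\mathbb C)$ we use the same notation with the ordinary trace.

We need three facts.

**(C1)** If $f$ is tame and $L$-Lipschitz on $\Delta^{2j}$, then $|\operatorname{ch}(f)|\le C_jL^{2j}\operatorname{Tr}f(x_0)$, where $C_j$ depends only on $j$.

Indeed, in each matrix summand $f$ has constant rank, and $|\operatorname{tr}(fy)|\le\|y\|\operatorname{rank}f$. Multiply the resulting estimates by the positive elements $v_i$ and add.

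**(C2)** For tame $f:\partial\Delta^{2j+1}\to M_n(\mathbb C)$, the number $\operatorname{ch}(f)$ is the integer representing $[f]-[f(x_0)]$ in $\widetilde K^0(S^{2j})\cong\mathbb Z$.

For smooth maps on the round sphere, this is Chern–Weil theory together with Bott's integrality theorem. In general, transport $f$ radially to the round sphere, mollify, and apply functional calculus. This gives smooth projections converging uniformly to $f$, whose derivatives are uniformly bounded and converge almost everywhere to $df$. Dominated convergence then applies.

**(C3)** For $j\ge1$ and $n\in\mathbb Z$, there is a tame map $b:\Delta^{2j}\to M_R(\mathbb C)$, for some $R$, which equals $1_j\oplus0$ on the boundary and has $\operatorname{ch}(b)=n$.

Indeed, every class in $\widetilde K^0(S^{2j})$ comes from a bundle of rank $j$. Take a smooth classifying map that is constant near the base point.

The point of the next lemma is that its constants do not depend on the matrix size or the rank.

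**Lemma 3.1.** *Given $m\ge1$ and $L\ge1$, there are $N$ and $L'$ with the following property. Let $f:\partial\Delta^m\to M_n(\mathbb C)$ be an $L$-Lipschitz projection-valued map with $[f]=[f(x_0)]$ in $K^0(\partial\Delta^m)$. Then $f\otimes(1_N\oplus0_N)$ extends to an $L'$-Lipschitz projection-valued map $\Delta^m\to M_n\otimes M_{2N}$ that is constant on $\frac12\Delta^m$.*

*Proof.* If $(N,L')$ works for a given $f$, then so does any pair consisting of a multiple of $N$ and a larger constant. If the lemma fails, choose for each $i$ a map $f_i$ into $M_{n_i}$ for which $(i!,i)$ does not work. We obtain a contradiction by finding one pair that works for every $f_i$.

Put $S=\partial\Delta^m$ and $E=\prod_iM_{n_i}$. The common Lipschitz bound makes $f=(f_i)$ a projection in $C(S,E)$. Let $e=f(x_0)$.

Each $f_i$ has constant rank, so every $f(x)$ is equivalent to $e$ in $E$. Hence there are an open cover $O_1,\dots,O_s$ of $S$ and continuous maps $v_a:O_a\to E$ with $v_a^*v_a=e$ and $v_av_a^*=f$. Take a subordinate partition of unity $(\psi_a)$. The row and the column with entries $\psi_a^{1/2}v_a$ show that

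$$\mathbf f\le s\mathbf e,\qquad\mathbf e\le s\mathbf f,$$

where boldface denotes classes in the Murray–von Neumann semigroup of $C(S,E)$. In particular, $f$ is equivalent to a projection $f'$ over $C(S,E_0)$, where $E_0=eEe$.

The algebra $E_0$ is a product of matrix algebras. So $K_1(E_0)=0$, and elements of $K_0(E_0)$ are determined by their coordinates. By the natural isomorphism

$$K_0(C(S,E_0))\cong K_0(E_0)\oplus K_{m-1}(E_0),$$

elements of $K_0(C(S,E_0))$ are also determined by their coordinates. The hypothesis therefore gives $[f']=[e]$ in this group. Since $e$ is the unit of $E_0$, we get $\mathbf f+t\mathbf e=\mathbf e+t\mathbf e$ for some $t\ge1$.

Put $r=st$. Both $\mathbf z=r\mathbf f$ and $\mathbf z=r\mathbf e$ dominate $t\mathbf e$, so both satisfy $\mathbf f+\mathbf z=\mathbf e+\mathbf z$. Iterating gives

$$2r\mathbf f=r\mathbf e+r\mathbf f=2r\mathbf e.$$

Let $N=2r$, $e_N=e\otimes1_N$ and $f_N=f\otimes1_N$. We have found $v\in C(S,M_N(E))$ with $v^*v=e_N$ and $vv^*=f_N$. We may assume that $v$ is Lipschitz. To arrange this, take a close Lipschitz approximation $v'$, put $w=f_Nv'e_N$, and replace $v$ by $w(w^*w)^{-1/2}$, with the inverse taken in the corner of $e_N$.

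Write the points of $\Delta^m$ as $b+\tau(x-b)$, where $b$ is the barycentre, $x\in S$ and $0\le\tau\le1$. Set $\vartheta=\max(0,\pi(\tau-\frac12))$ and

$$z=\begin{pmatrix}(\sin\vartheta)\,v(x)\\(\cos\vartheta)\,e_N\end{pmatrix}.$$

Then $z^*z=e_N$. So $zz^*$ is a Lipschitz projection-valued map, equal to $f_N\oplus0$ on $S$ and constant on $\frac12\Delta^m$. Its coordinates give the required extensions for all the $f_i$, with a common Lipschitz constant. ∎

**Lemma 3.2.** *Given $m\ge1$ and $L\ge1$, there is $L''$, depending only on $m$ and $L$, with the following property. Let $\mathcal B$ be a coefficient algebra, let $q\in\mathcal B$ be a nonzero projection, and let $f:\partial\Delta^m\to\operatorname{Gr}(q)$ be tame and $L$-Lipschitz.*

1. *If $m$ is odd and $\operatorname{ch}(f)=0$, then $f$ has a tame $L''$-Lipschitz extension $\Delta^m\to\operatorname{Gr}(q)$.*
2. *If $m$ is even, there is $\chi\in V$ such that, over any enlargement of $\mathcal B$ whose $K_0$-group contains $\chi$, the map $f$ has a tame $L''$-Lipschitz extension $h:\Delta^m\to\operatorname{Gr}(q)$ with $\operatorname{ch}(h)=0$.*

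*Proof.* Let $f$ take values in the finite-dimensional algebra $F$. The class $[f]-[f(x_0)]$ corresponds to an element $\kappa\in K_{m-1}(F)$, naturally in $F$. If $m$ is even, this group is zero. If $m$ is odd, (C2) gives $\operatorname{Tr}\kappa=\operatorname{ch}(f)=0$, so by (P2) we may enlarge $F$ until $\kappa=0$.

Apply Lemma 3.1 in each summand of $F$, and compose with the homomorphism of (P3). This gives a tame $L'$-Lipschitz extension $h_0$ of $f$, with a constant value $e$ on $\frac12\Delta^m$. Its $K_0$-class is constant, so it takes values in $\operatorname{Gr}(q)$. This proves (1).

Now let $m=2j$ and put $\chi=\operatorname{ch}(h_0)$. We may assume $\chi\ne0$. By (C1), $|\chi|\le M\operatorname{Tr}e$ for a positive integer $M$ depending only on $m$ and $L$. By (C3), fix maps $b_\pm:\frac12\Delta^m\to M_R(\mathbb C)$ with boundary value $1_j\oplus0$ and $\operatorname{ch}(b_\pm)=\pm jM$. These maps also depend only on $m$ and $L$.

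Enlarge $\mathcal B$ so that $\chi\in K_0(\mathcal B)$. By (P1), there are matrix units $(e_{ab})_{a,b\le R}$ in $\mathcal M_q$ with

$$\operatorname{Tr}e_{11}=\frac{|\chi|}{jM},\qquad\sum_{a\le j}e_{aa}\le e,\qquad e_{aa}e=0\quad(a>j).$$

The first $j$ diagonal units fit under $e$ because $|\chi|/M\le\operatorname{Tr}e$. The others are placed in unused rows and columns. On $\frac12\Delta^m$, replace $h_0$ by

$$\Big(e-\sum_{a\le j}e_{aa}\Big)+\sum_{a,b}(b_\pm)_{ab}\,e_{ab}.$$

This is the orthogonal sum of a constant projection and a copy of $b_\pm$, and it equals $e$ on the boundary of $\frac12\Delta^m$. The replacement changes the Chern integral by $\pm jM\operatorname{Tr}e_{11}=\pm|\chi|$. Choose the sign that cancels $\chi$. The new Lipschitz constant is bounded in terms of $L'$ and those of $b_\pm$. ∎

## 4. An equivariant family of projections

We now begin the proof of Theorem B. Since $H_\alpha$ maps to zero in $K_0(A\rtimes G)$, stable finiteness implies (K). It remains to show that (K) implies AF-embeddability.

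Adjoining a unit to $A$ and $\mathcal A$ does not change $H_\alpha$. It also preserves (K), because a projection over the unitisation whose class lies in $K_0(A)$ is a projection over $A$. So assume that $1\in\mathcal A$ and that (K) holds.

Apply Lemma 2.1 to $K_0(A)/H_\alpha$ and the image of $K_0(A)^+\setminus\{0\}$. We obtain a totally ordered real vector space $V$ and an $\alpha$-invariant homomorphism $\rho:K_0(A)\to V$ with $\rho[e]>0$ for every nonzero projection $e$. These elements span $V$, so $u=\rho[1]$ is an order unit. Choose a coefficient algebra $\mathcal B$ and a unital \*-homomorphism $\varphi:\mathcal A\to\mathcal B$ inducing $\rho$.

Let $\mathcal K\cong M_\infty(\mathcal B)$ be the algebra of finitely supported matrices over $\mathcal B$ indexed by $G\times\mathbb N$. For $a\in\mathcal A$, let $\pi(a)$ be the diagonal matrix with entry $\varphi(\alpha_h^{-1}(a))$ at $(h,n)$. Let $\ell_g$ be the permutation matrix of $(h,n)\mapsto(gh,n)$. Because $\mathcal A$ is invariant, all these matrices multiply $\mathcal K$ into itself, and

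$$\ell_g\pi(a)\ell_g^*=\pi(\alpha_g(a)).$$

For a finite-dimensional \*-subalgebra $D\subseteq\mathcal A$ containing $1$, let $\mathcal P(D)$ be the set of projections $p\in\mathcal K$ that commute with $\pi(D)$ and satisfy

$$\operatorname{Tr}(\pi(e)p)=\rho[e]\quad\text{for all projections }e\in D.$$

Then $\mathcal P(D')\subseteq\mathcal P(D)$ when $D\subseteq D'$, and $\ell_g\mathcal P(D)\ell_g^*=\mathcal P(\alpha_g(D))$.

Choose one minimal projection $e_r$ in each summand of $D$, and put $q_r=\varphi(e_r)$. The map $x\mapsto(\pi(e_r)x)_r$ is a \*-isomorphism from the commutant of $\pi(D)$ in $\mathcal K$ onto $\bigoplus_r\pi(e_r)\mathcal K\pi(e_r)$. By invariance of $\rho$, every diagonal entry of $\pi(e_r)$ is equivalent to $q_r$. So conjugation by a diagonal partial isometry identifies the $r$th summand with $\mathcal M_{q_r}$, preserving $\operatorname{Tr}$. We obtain an isometric identification

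$$\mathcal P(D)\cong\prod_r\operatorname{Gr}(q_r),\tag{4.1}$$

where the product has the maximum metric. It preserves tameness and is compatible with enlarging $\mathcal B$.

Let $EG$ be Milnor's infinite join. Its vertices are the pairs $(g,i)\in G\times\mathbb N$, and we call $i$ the *colour* of the vertex. Its simplices are the nonempty finite sets of vertices with distinct colours. We regard points of $EG$ as probability measures on simplices and use the $\ell^1$-metric. Ordering vertices by colour identifies each $m$-simplex with $\Delta^m$. Left translation by $G$ respects these identifications and is free on the set of simplices.

Given finite-dimensional \*-subalgebras $D_i\subseteq\mathcal A$ containing $1$, one for each colour, put

$$D_\sigma=\bigcap_{(g,i)\in\sigma}\alpha_g(D_i).$$

Then $D_{g\sigma}=\alpha_g(D_\sigma)$, and $D_\sigma\subseteq D_\tau$ whenever $\tau$ is a face of $\sigma$.

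**Proposition 4.1.** *There are constants $L_m\ge1$, depending only on $m$, with the following property. For every choice of $(D_i)$, after enlarging $\mathcal B$, there is a map $p:EG\to\mathcal K$ such that:*

1. *$p(g\xi)=\ell_gp(\xi)\ell_g^*$ for all $g$ and $\xi$;*
2. *$p$ maps each simplex $\sigma$ into $\mathcal P(D_\sigma)$;*
3. *$p$ is $L_m$-Lipschitz on the $m$-skeleton.*

*Proof.* We construct $p$ by induction over the skeleta. In addition to (1)–(3), we require that $p$ be tame on each simplex, and that

$$\int_\sigma\operatorname{Tr}\big(\pi(a)\,p\,(dp)^{2j}\big)=0\qquad\text{whenever }\dim\sigma=2j>0\text{ and }a\in D_\sigma.\tag{4.2}$$

On $\sigma$, the algebra $\pi(D_\sigma)$ commutes with $p$ and its derivatives. So the left side of (4.2) is a trace as a function of $a\in D_\sigma$. For a projection $a$, it is a fixed nonzero multiple of $\operatorname{ch}(\pi(a)p|_\sigma)$. Hence (4.2) holds exactly when each component of $p|_\sigma$ under (4.1) has Chern integral zero.

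At the vertex $(g,i)$, let $p$ be the diagonal matrix unit at $(g,0)$. This lies in $\mathcal P(D)$ for every $D$, by invariance of $\rho$. Take $L_0=1$.

Suppose that $p$ has been constructed on the $(m-1)$-skeleton. Choose one $m$-simplex $\sigma$ in each $G$-orbit. The map $p|_{\partial\sigma}$ is tame and $L_{m-1}$-Lipschitz, with values in $\mathcal P(D_\sigma)$. Let $f_r:\partial\sigma\to\operatorname{Gr}(q_r)$ be its components under (4.1), with corresponding minimal projections $e_r\in D_\sigma$.

*Suppose $m$ is odd.* Then $\operatorname{ch}(f_r)=0$. For $m=1$, this holds because both endpoint values have the same trace. For $m\ge3$, we have $e_r\in D_\sigma\subseteq D_\tau$ for each $(m-1)$-face $\tau$, so each face contributes zero by (4.2). Lemma 3.2(1) now extends each $f_r$.

*Suppose $m$ is even.* There are only countably many pairs $(\sigma,r)$. So a single enlargement of $\mathcal B$ accommodates all the elements $\chi$ supplied by Lemma 3.2(2). We then extend each $f_r$ with Chern integral zero, which gives (4.2) on $\sigma$.

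In both cases, reassemble the components by (4.1) and define $p$ on the translates of $\sigma$ by (1). This is consistent because $G$ acts freely on simplices and $p$ is already equivariant on their boundaries. Conditions (2) and (4.2) pass to translates. On every simplex of dimension at most $m$, the map $p$ now has Lipschitz constant at most $L=\max(L'',L_{m-1})$, which depends only on $m$.

To prove (3), let $\xi,\eta$ lie in the $m$-skeleton and put $\delta=\|\xi-\eta\|_1$. If $\delta=2$, then $\|p(\xi)-p(\eta)\|\le1\le\delta$. Otherwise, let $\zeta$ be the normalisation of the pointwise minimum $\xi\wedge\eta$, which has mass $1-\delta/2$. The point $\zeta$ shares a simplex with each of $\xi$ and $\eta$, and is within distance $\delta$ of each. So $L_m=2L$ works.

Finally, take the union of the successive enlargements of $\mathcal B$. ∎

## 5. Proof of Theorem B

Choose finite symmetric sets $T_1\subseteq T_2\subseteq\cdots$ with union $G$. Partition the colours into finite blocks $I_n$ with $|I_n|=1+\operatorname{asdim}\langle T_n\rangle$.

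We use the following result [19, Theorem C]. *If a countable amenable group acts on a compact metrizable space with an invariant probability measure of full support, then the crossed product is AF-embeddable.*

**Lemma 5.1.** *Let $\varepsilon_n>0$ be given. There is a compact metrizable $G$-space $\Omega\neq\emptyset$ with $C(\Omega)\rtimes G$ AF-embeddable, together with finite subcomplexes $Y_n\subseteq EG$ using only colours in $I_n$ and continuous maps $f_n:\Omega\to Y_n$, such that*

$$\|f_n(gx)-gf_n(x)\|_1\le\varepsilon_n\qquad(g\in T_n,\ x\in\Omega).\tag{5.1}$$

*Proof.* We first define $f_n$ on $G$ itself. Let $\operatorname{dist}(x,y)$ be the $T_n$-word length of $xy^{-1}$, taken to be infinite if $xy^{-1}\notin\langle T_n\rangle$. Fix $R\ge4|I_n|/\varepsilon_n$.

Apply the definition of asymptotic dimension to $\langle T_n\rangle$, and copy the result to each right coset. This gives a cover $\bigsqcup_{i\in I_n}\mathcal U_i$ of $G$ by nonempty sets of uniformly bounded diameter, in which distinct members of each $\mathcal U_i$ are more than $2R$ apart. Choose $z_U\in U$ and put

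$$\psi_U(x)=\max\big(0,1-\operatorname{dist}(x,U)/R\big),$$

$$f_n(x)=\Big(\sum_U\psi_U(x)\Big)^{-1}\sum_{i\in I_n}\sum_{U\in\mathcal U_i}\psi_U(x)\,\delta_{(xz_U^{-1},\,i)}.$$

At most one $U$ of each colour contributes, and the contributing elements $xz_U^{-1}$ have bounded word length. So $f_n$ takes values in a finite subcomplex $Y_n$.

We have $\sum_U\psi_U(x)\ge1$, and $\sum_U|\psi_U(gx)-\psi_U(x)|\le2|I_n|/R$ for $g\in T_n$. Normalising at most doubles the last bound. So (5.1) holds for $x\in G$.

Now regard $(f_n)_n$ as a point of the compact metrizable space $(\prod_nY_n)^G$, on which $G$ acts by $(g\omega)(h)=\omega(hg)$. On the orbit of this point, and hence on its closure, the continuous maps $\omega\mapsto\omega(1)_n$ satisfy (5.1). Let $\Omega$ be a minimal nonempty closed invariant subset of the orbit closure. By amenability it carries an invariant probability measure, which has full support by minimality. ∎

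**Remark.** For $G=\mathbb Z^k$, the appeal to [19] can be avoided. Take $\Omega=\mathbb Z_2^k$, where $\mathbb Z_2$ denotes the 2-adic integers, and use blocks of colours identified with $(\mathbb Z/2)^k$. For a large power $N$ of $2$, put

$$f_n(x)=\sum_{g\in\mathbb Z^k,\ x-g\in N\Omega}\ \prod_{l=1}^k\max\Big(0,1-\frac{|g_l|}N\Big)\,\delta_{(g,\ (x-g)/N\bmod2)}.$$

The error in (5.1) is at most $2\|g\|_1/N$. The crossed product is a tensor power of a Bunce–Deddens algebra, so it is AF-embeddable by [15].

We now construct the embedding.

**Step 1: transport along segments.** For projections with $\|p-q\|\le\frac12$, put

$$v(q,p)=qp\,\big(1-(p-q)^2\big)^{-1/2}.$$

The element $(p-q)^2$ commutes with $p$ and $q$, and $p(1-(p-q)^2)=pqp$. It follows that $v(q,p)$ is a partial isometry from $p$ to $q$. By the binomial series, it is Lipschitz in $(p,q)$ with an absolute constant.

Let $p$ be any map as in Proposition 4.1. Suppose that $\xi,\eta\in EG$ use only colours in $I_n$ and $I_{n+1}$ respectively. The segment between them lies in a simplex of dimension at most $m_n=|I_n|+|I_{n+1}|-1$. Put $J=\lceil4L_{m_n}\rceil$ and $p_l=p\big((1-l/J)\xi+(l/J)\eta\big)$. Then $\|p_{l+1}-p_l\|\le\frac12$, so

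$$w_n(\xi,\eta)=v(p_J,p_{J-1})\cdots v(p_1,p_0)$$

is a partial isometry from $p(\xi)$ to $p(\eta)$. It satisfies $w_n(g\xi,g\eta)=\ell_gw_n(\xi,\eta)\ell_g^*$ and

$$\|w_n(\xi,\eta)-w_n(\xi',\eta')\|\le\Gamma_n\big(\|\xi-\xi'\|_1+\|\eta-\eta'\|_1\big).\tag{5.2}$$

The constant $\Gamma_n$ depends only on $m_n$. In particular, it does not depend on $(D_i)$.

**Step 2: the choices.** We make the following choices, in this order.

1. Choose $\varepsilon_n>0$ with $\Gamma_n(\varepsilon_n+\varepsilon_{n+1})\le2^{-n}$.
2. Choose $\Omega$, $Y_n$ and $f_n$ by Lemma 5.1.
3. Write $\mathcal A=\bigcup_nF_n$ with $1\in F_1\subseteq F_2\subseteq\cdots$ finite-dimensional. For $i\in I_n$, choose $D_i$ containing $\alpha_g^{-1}(F_n)$ for each of the finitely many vertices $(g,i)$ of $Y_n$.
4. Choose $\mathcal B$ and $p$ by Proposition 4.1.

Then $F_n\subseteq D_\sigma$ for every simplex $\sigma$ whose vertices lie in $Y_n\cup Y_{n+1}$.

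Let $K$ be the AF algebra obtained by completing $\mathcal K$, and put $Z=K\otimes(C(\Omega)\rtimes G)$. The algebra $Z$ is AF-embeddable. Write $u_g$ for the canonical unitaries of a crossed product. The homomorphism $\pi\otimes1$ and the unitaries $U_g=\ell_g\otimes u_g$ form a covariant pair, so they give a unital \*-homomorphism

$$\Pi:A\rtimes G\to M(Z).$$

Define elements of $C(\Omega,K)\subseteq Z$ by

$$P_n(x)=p(f_n(x)),\qquad W_n(x)=w_n(f_n(x),f_{n+1}(x)).$$

Then $W_n^*W_n=P_n$ and $W_nW_n^*=P_{n+1}$, and $W_n$ commutes with $\Pi(F_n)$. Moreover,

$$(U_gW_nU_g^*)(gx)=w_n\big(gf_n(x),gf_{n+1}(x)\big).$$

So (5.1) and (5.2) give $\|[U_g,W_n]\|\le2^{-n}$ for $g\in T_n$. Consequently

$$\sum_n\|[\Pi(y),W_n]\|<\infty\tag{5.3}$$

for every $y$ in the dense \*-subalgebra $\operatorname{span}\{au_g:a\in\mathcal A,\ g\in G\}$.

**Step 3: the limit.** Put $X_1=P_1$ and $X_{n+1}=W_nX_n$, so that $X_nX_n^*=P_n$. Define completely positive contractions $\Phi_n:A\rtimes G\to Z$ by $\Phi_n(y)=X_n^*\Pi(y)X_n$. Then

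$$\Phi_{n+1}(y)-\Phi_n(y)=X_n^*W_n^*[\Pi(y),W_n]X_n.$$

By (5.3) and density, the maps $\Phi_n$ converge pointwise in norm to a map $\Phi$. Since $P_n=W_n^*W_n$, applying (5.3) to $y$ and $y^*$ also gives $\|[\Pi(y),P_n]\|\to0$. Hence $\Phi$ is a \*-homomorphism.

**Step 4: injectivity.** Let $e\in F_n$ be a nonzero projection. Then $\Phi(e)=\Phi_n(e)$, and this projection is equivalent to $\Pi(e)P_n$. The latter is nonzero because $\operatorname{Tr}(\pi(e)P_n(x))=\rho[e]>0$. So $\Phi$ is isometric on every $F_n$, and hence on $A$.

Let $E_A:A\rtimes G\to A$ and $E_Z:Z\to C(\Omega,K)$ be the canonical conditional expectations. Since $X_n\in C(\Omega,K)$, checking on the elements $au_g$ gives $E_Z\Phi_n=\Phi_nE_A$. Therefore $E_Z\Phi=\Phi E_A$.

If $\Phi(y)=0$, then $\Phi(E_A(y^*y))=0$, so $E_A(y^*y)=0$. As $G$ is amenable, $E_A$ is faithful, and so $y=0$. Thus $A\rtimes G$ embeds in $Z$, and Theorem B is proved. ∎

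## 6. Higher-rank graphs

### Duality

We use a concrete form of Takai duality. Let $\gamma$ be an action of $\mathbb T^k$ on a C\*-algebra $C$, with spectral subspaces $C_n$ for $n\in\mathbb Z^k$. Put

$$\widehat C=\overline{\operatorname{span}}\{x\otimes e_{m,n}:x\in C_{m-n}\}\subseteq C\otimes\mathbb K(\ell^2\mathbb Z^k).$$

Let $\mathbb Z^k$ act on $\widehat C$ by $\alpha_g(x\otimes e_{m,n})=x\otimes e_{m+g,n+g}$. Then

$$\widehat C\rtimes_\alpha\mathbb Z^k\cong C\otimes\mathbb K.\tag{6.1}$$

Indeed, the inclusion of $\widehat C$ and the translation unitaries give a surjection from left to right. It is injective on $\widehat C$, and it intertwines the dual action with $z\mapsto\gamma_{\bar z}\otimes\operatorname{Ad}(\operatorname{diag}(z^n))$. So it is injective.

### Definitions

A $k$-graph is a countable category $\Lambda$ with a degree functor $d:\Lambda\to\mathbb N^k$ having the unique factorisation property. Put

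$$\operatorname{MCE}(\mu,\nu)=\{\lambda\in\mu\Lambda\cap\nu\Lambda:d(\lambda)=d(\mu)\vee d(\nu)\}.$$

The graph is *finitely aligned* if all these sets are finite. Row-finite graphs are finitely aligned. A set $F\subseteq v\Lambda$ is *exhaustive* if every path in $v\Lambda$ has a common extension with some member of $F$.

Let $c$ be a normalised 2-cocycle on $\Lambda$. The algebra $C=C^*(\Lambda,c)$ of [16, 22] is universal for partial isometries $s_\lambda$ satisfying the following relations, where $q_\lambda=s_\lambda s_\lambda^*$.

- The $s_v$, for $v\in\Lambda^0$, are mutually orthogonal projections, and $s_\lambda^*s_\lambda=s_{s(\lambda)}$.
- $s_\mu s_\nu=c(\mu,\nu)s_{\mu\nu}$ whenever $s(\mu)=r(\nu)$.
- $q_\mu q_\nu=\sum_{\lambda\in\operatorname{MCE}(\mu,\nu)}q_\lambda$.
- $\prod_{\lambda\in F}(s_v-q_\lambda)=0$ for every finite exhaustive set $F\subseteq v\Lambda$.

Every $s_\lambda$ is nonzero [22], and there is a gauge action $\gamma_z(s_\lambda)=z^{d(\lambda)}s_\lambda$. If $\Lambda$ is row-finite with no sources, then $s_v=\sum_{\lambda\in v\Lambda^n}q_\lambda$, and $c=1$ gives the usual algebra $C^*(\Lambda)$.

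For $s(\mu)=s(\nu)$ and $s(\eta)=s(\omega)$, the relations give

$$s_\mu s_\nu^*\,s_\eta s_\omega^*=\sum_{\substack{\nu\xi=\eta\zeta\\ d(\xi)\wedge d(\zeta)=0}}c(\mu,\xi)\,\overline{c(\nu,\xi)}\,c(\eta,\zeta)\,\overline{c(\omega,\zeta)}\ s_{\mu\xi}s_{\omega\zeta}^*.\tag{6.2}$$

The sum is finite, since it is indexed by $\operatorname{MCE}(\nu,\eta)$. Hence $\mathcal C_n=\operatorname{span}\{s_\mu s_\nu^*:d(\mu)-d(\nu)=n\}$ is dense in $C_n$, and

$$\mathcal A=\operatorname{span}\{x\otimes e_{m,n}:x\in\mathcal C_{m-n}\}$$

is a dense $\alpha$-invariant \*-subalgebra of $\widehat C$.

**Lemma 6.1.** *The algebra $\mathcal A$ is ultramatricial.*

*Proof.* For $h\in\mathbb Z^k$, let $\mathcal A_h$ be the span of the elements

$$x^h_{\mu,\nu}=s_\mu s_\nu^*\otimes e_{d(\mu)-h,\ d(\nu)-h},\qquad s(\mu)=s(\nu).$$

These satisfy $x^h_{\mu,\nu}x^h_{\eta,\omega}=\delta_{\nu,\eta}x^h_{\mu,\omega}$, so $\mathcal A_h$ is locally finite-dimensional. Also $\mathcal A=\sum_h\mathcal A_h$, and (6.2) gives $\mathcal A_h\mathcal A_{h'}\subseteq\mathcal A_{h\vee h'}$.

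Any finite subset of $\mathcal A$ lies in a subalgebra $\sum_{h\in H}\mathcal A_h$ with $H$ finite and closed under $\vee$. List $H$ so that larger elements come before smaller ones. The partial sums then form a chain of ideals in this subalgebra, and each successive quotient is a quotient of some $\mathcal A_h$. An extension of locally finite-dimensional algebras is locally finite-dimensional [11, §6.4]. So $\mathcal A$ is locally finite-dimensional. It is a countable-dimensional \*-subalgebra of a C\*-algebra, and hence ultramatricial. ∎

### Proof of Theorem A

The implications (a)⇒(b)⇒(c) hold in general.

Let $R=\operatorname{span}_{\mathbb Z}\{q_\lambda\}\subseteq C$, and let $N\subseteq R$ be the subgroup generated by the elements $q_\lambda-q_{s(\lambda)}$. The ring $R$ is commutative and generated by projections. It is therefore a directed union of rings spanned by finitely many orthogonal projections.

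We first check that whether an integer combination of the $q_\lambda$ is positive, or zero, does not depend on $c$. This is determined by which finite products $\prod_{\lambda\in E}q_\lambda\prod_{\lambda\in E'}(1-q_\lambda)$, with $E\ne\emptyset$, vanish. By the relations, each such product is an orthogonal sum of projections

$$s_\mu\Big(\prod_{\xi\in F}(s_{s(\mu)}-q_\xi)\Big)s_\mu^*,$$

where the paths $\mu$ and the finite sets $F\subseteq s(\mu)\Lambda$ do not depend on $c$. This projection is zero if $F$ is exhaustive. Otherwise it dominates some $q_{\mu\eta}\ne0$. Thus, for any $c$, condition (d) says that $N$ contains no nonzero positive element.

**(c)⇒(d).** There is an additive map $R\to K_0(C)$ sending each projection to its class, and it vanishes on $N$. A nonzero positive element of $R$ is a sum of nonzero projections. By stable finiteness its image is nonzero, so it does not lie in $N$.

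**(d)⇒(a).** Apply Lemma 2.1 to $R/N$ and the image of the nonzero positive elements. The resulting map $R\to V$ extends to a linear map

$$\tau_0:\operatorname{span}_{\mathbb C}\{q_\lambda\}=R\otimes\mathbb C\to V_{\mathbb C}.$$

It is strictly positive on nonzero positive elements, and $\tau_0(q_\lambda)=\tau_0(q_{s(\lambda)})$.

For $x=\sum a_{\mu,\nu}s_\mu s_\nu^*\in\mathcal C_0$, with $d(\mu)=d(\nu)$ in each term, put $\Psi(x)=\sum a_{\mu,\mu}q_\mu$. Let $z_1,\dots,z_t$ be the minimal projections of the algebra generated by the $q_\mu$ and $q_\nu$ that occur. Distinct paths of equal degree have orthogonal range projections, so

$$\Psi(x)=\sum_az_axz_a,\qquad x=x\sum_az_a.$$

These identities show that $\Psi$ is well defined, and that it maps nonzero positive elements to nonzero positive elements. So $\tau=\tau_0\circ\Psi$ is strictly positive on nonzero positive elements of $\mathcal C_0$.

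Let $x=s_\mu s_\nu^*\in\mathcal C_n$ and $y=s_\eta s_\omega^*\in\mathcal C_{-n}$. By (6.2), both $\tau(xy)$ and $\tau(yx)$ equal

$$\sum c(\mu,\xi)\,\overline{c(\nu,\xi)}\,c(\eta,\zeta)\,\overline{c(\omega,\zeta)}\ \tau_0(q_{s(\xi)}),$$

summed over the pairs $(\xi,\zeta)$ with $\nu\xi=\eta\zeta$, $\mu\xi=\omega\zeta$ and $d(\xi)\wedge d(\zeta)=0$. Therefore

$$\sum x_{m,n}\otimes e_{m,n}\longmapsto\sum_n\tau(x_{n,n})$$

is an $\alpha$-invariant $V_{\mathbb C}$-valued trace on $\mathcal A$. It is strictly positive on nonzero projections, since their diagonal entries are positive and not all zero.

This trace induces a homomorphism $K_0(\widehat C)\to V$ that vanishes on $H_\alpha$ and is strictly positive on nonzero positive classes. So (K) holds. By Lemma 6.1, Theorem B and (6.1), the algebra $C\otimes\mathbb K$ is AF-embeddable, and hence so is $C$.

Now suppose that $\Lambda$ is row-finite with no sources, and put $H=\sum_i\operatorname{im}(1-A_i^t)$. Note that $A_i^t\delta_v=\sum_{\lambda\in v\Lambda^{e_i}}\delta_{s(\lambda)}$.

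**(c)⇒(e).** The homomorphism $\mathbb Z\Lambda^0\to K_0(C)$ given by $\delta_v\mapsto[s_v]$ vanishes on $H$. By stable finiteness, it is nonzero on every nonzero element of $\mathbb N\Lambda^0$.

**(e)⇒(f).** Apply Lemma 2.1 to $\mathbb Z\Lambda^0/H$ and the image of $\mathbb N\Lambda^0\setminus\{0\}$. Let $g(v)$ be the image of $\delta_v$. The required identity holds for $n=e_i$, and hence for all $n$ by unique factorisation.

**(f)⇒(d).** Let $x=\sum_\lambda a_\lambda(q_\lambda-q_{s(\lambda)})\in N$ be positive. Choose $n\in\mathbb N^k$ dominating all the degrees that occur. Expand $x=\sum_{\eta\in\Lambda^n}b_\eta q_\eta$. These $q_\eta$ are nonzero and mutually orthogonal, so every $b_\eta\ge0$. The additive map on their integer span defined by $q_\eta\mapsto g(s(\eta))$ sends both $q_\lambda$ and $q_{s(\lambda)}$ to $g(s(\lambda))$. Hence $\sum b_\eta\,g(s(\eta))=0$, which forces $x=0$. ∎

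## 7. Proof of Proposition D

Let $P$ be the nonnegative spectral projection of the translation-invariant Dirac operator on $L^2(\mathbb T^3,\mathbb C^2)$. Let $\mathcal T$ be the C\*-algebra generated by the compact operators on the range of $P$ and the Toeplitz operators $T_f=PfP$, for $f\in C(\mathbb T^3)$. It is an extension of $C(\mathbb T^3)$ by $\mathbb K$. For smooth $w:\mathbb T^3\to U(n)$, the Toeplitz index theorem [2] gives

$$\operatorname{ind}T_w=\pm\frac1{24\pi^2}\int_{\mathbb T^3}\operatorname{tr}\big((w^{-1}dw)^3\big).$$

So every character $z^g$ has index zero, while a map $\mathbb T^3\to SU(2)$ of degree one has index $\pm1$. Consequently $M_2(\mathcal T)$ contains a non-unitary isometry.

Translations give an action of $\mathbb T^3$ on $\mathcal T$ for which $T_{z^g}$ has degree $g$. In the notation of (6.1), put

$$A=\widehat{\mathcal T}+\mathbb K\otimes\mathbb K(\ell^2\mathbb Z^3).$$

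Let $\alpha$ be the action of $\mathbb Z^3$ on $A$ by translation of matrix indices.

The quotient of $A$ by the ideal $\mathbb K\otimes\mathbb K$ is the closed span of the matrix units $z^{m-n}\otimes e_{m,n}$, so it is isomorphic to $\mathbb K$. Hence $A$ is AF [7, §III.6]. The group $K_0(A)$ is generated by the class of a rank-one projection in the ideal and the class of $1\otimes e_{0,0}$.

The first class is clearly fixed by $\alpha$. Since $T_{z^g}$ has index zero, it has a unitary compact perturbation $y$. Then $y\otimes e_{g,0}\in A$ is a partial isometry from $1\otimes e_{0,0}$ to $\alpha_g(1\otimes e_{0,0})$. So $\alpha$ is trivial on $K_0(A)$.

On the other hand, $A\rtimes\mathbb Z^3$ contains $\widehat{\mathcal T}\rtimes\mathbb Z^3\cong\mathcal T\otimes\mathbb K$, so it is not stably finite. ∎
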